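\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newcommand{\bbC}{\mathbb C}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\sO}{\mathscr O}
\newcommand{\sX}{\mathscr X}
\newcommand{\sC}{\mathscr C}
\newcommand{\ddc}{dd^c}
\newcommand{\bp}{\bar\partial}
\DeclareMathOperator{\Supp}{Supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=*}

\title{Curves with ample normal bundle move as positive currents}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14C25, 32U40, 32J27, 32F10}
\keywords{ample normal bundle, positive current, Hartshorne's conjecture, dual K\"ahler cone, balanced metric}

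\begin{document}

\begin{abstract}
Hartshorne conjectured that a submanifold with ample normal bundle has a multiple which moves. We settle the analogous problem for closed positive currents in every dimension and codimension. A compact curve with ample normal bundle in any complex manifold is $\ddc$-equivalent, inside each of its neighbourhoods, to a smooth closed positive form. In contrast, for all $2\leq d\leq n-2$ there is a $d$-dimensional submanifold of a projective $n$-fold which has ample normal bundle and is rigid as a current. The original conjecture, for multiples of a curve as a cycle, is not decided here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The positivity of the normal bundle of a submanifold has long been used to study the way it sits in the ambient space. A smooth divisor with ample normal bundle in a projective manifold has a base point free multiple (\cite[III, Theorem 4.2]{Har70}). Hartshorne proposed in \cite[III, Conjecture 4.4]{Har70} an extension to higher codimension: if $Y$ is a submanifold of a projective manifold $X$ and $N_{Y/X}$ is ample, then some multiple of the cycle $Y$ should move in a large algebraic family. This turned out to be false for surfaces.

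\begin{thm}[{\cite{FL82}}]\label{thm:FL}
There is a smooth surface with ample normal bundle in a projective fourfold, no multiple of which moves.
\end{thm}

\noindent For curves the conjecture is, to our knowledge, still open. The general results in this case concern the numerical class of the curve. Oguiso and Peternell \cite{OP04} studied curves with ample normal bundle in compact K\"ahler manifolds and raised the question whether their classes lie in the interior of the dual K\"ahler cone; see also \cite{Lin}. For projective manifolds this was answered by Ottem.

\begin{thm}[{\cite{Ott16}}]\label{thm:Ottem}
Let $X$ be a projective manifold and $Y\subseteq X$ a submanifold of positive dimension with ample normal bundle. A pseudoeffective $\bbR$-divisor which is numerically trivial on $Y$ has numerical dimension zero. If $Y$ is a curve, then its class lies in the interior of the cone of curves.
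\end{thm}

\noindent The class of such a curve also belongs to the movable cone, see \cite{Lau19}. These results give no control on the position of the cycles which represent the class. Hartshorne's conjecture, on the other hand, predicts new cycles in arbitrarily small neighbourhoods of the curve.

In this paper, we keep the condition on supports and allow closed positive currents in place of cycles. We say that a compact submanifold $Y\subseteq X$ of dimension $d$ \emph{moves as a current} if every neighbourhood of $Y$ contains the support of a compactly supported, closed, strongly positive current of bidimension $(d,d)$ which is not a multiple of $[Y]$. This holds whenever a multiple of $Y$ moves as a cycle. Our main result shows that curves with ample normal bundle have this property in a strong form.

\begin{thm}\label{thm:main}
Let $X$ be a complex manifold of dimension $n\geq 2$ and let $C\subseteq X$ be a smooth compact curve with ample normal bundle. For every open neighbourhood $U$ of $C$, there is a real current $G$ of bidegree $(n-2,n-2)$ with compact support in $U$ such that
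\[
\Omega=[C]+\ddc G
\]
is a smooth positive form, strictly positive at every point of $C$.
\end{thm}

\noindent Here $X$ is not assumed to be compact or K\"ahler, and there is no condition on the genus of $C$. Ampleness cannot be weakened to strict nefness (see Example \ref{ex:Mumford}).

Since currents are much more flexible than cycles, one may ask whether they also repair the failure in Theorem \ref{thm:FL}. They do not.

\begin{thm}\label{thm:rigid}
Let $2\leq d\leq n-2$. There exist a projective manifold $X$ of dimension $n$, a submanifold $Y$ of dimension $d$ with ample normal bundle, and a Zariski open neighbourhood $U$ of $Y$, such that every closed strongly positive current of bidimension $(d,d)$ with compact support in $U$ is a multiple of $[Y]$.
\end{thm}

Together with Hartshorne's theorem on divisors, these two results give a complete answer to the moving problem for currents.

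\begin{cor}\label{cor:complete}
Let $1\leq d\leq n-1$. All $d$-dimensional submanifolds with ample normal bundle of projective $n$-folds move as currents if and only if $d=1$ or $d=n-1$.
\end{cor}

We stress that Theorem \ref{thm:main} falls short of Hartshorne's conjecture for curves. We do not know whether $\Omega$ can be approximated by positive combinations of compact curves in $U$ when $X$ is projective. The form $\Omega$ nevertheless serves several of the purposes for which one would use a family of curves. As an application, we extend Theorem \ref{thm:Ottem} to the K\"ahler setting of Oguiso and Peternell.

\begin{cor}\label{cor:Kahler}
Let $X$ be a compact K\"ahler manifold and $C\subsetneq X$ a smooth compact curve with ample normal bundle. Then $\alpha\cdot C\geq0$ for every pseudoeffective class $\alpha\in H^{1,1}(X,\bbR)$. If $\alpha\cdot C=0$, then $\alpha$ is the class of its divisorial negative part, and this divisor is disjoint from $C$. In particular, the class of $C$ lies in the interior of the dual of the K\"ahler cone.
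\end{cor}

Recall that a Hermitian metric $\omega$ on an $n$-fold is \emph{balanced} if $d\omega^{n-1}=0$. The next statement extends the classical fact that twistor spaces are balanced (see \cite{Mic82}). The curves in it are not required to deform.

\begin{cor}\label{cor:balanced}
A smooth compact curve with ample normal bundle has a neighbourhood which carries a balanced metric. A compact complex manifold in which every point lies on such a curve is balanced.
\end{cor}

To prove Theorem \ref{thm:main}, we degenerate $X$ to the normal bundle of $C$, and the normal bundle to a sum of stable bundles. The summands are projectively flat by the theorem of Narasimhan and Seshadri, and this allows us to write down $\Omega$ on the limit. There are two difficulties in going back. A closed form need not deform to a closed form of pure type, and we remove this obstruction by means of the circle action on the limit. Moreover, a compactly supported positive form is degenerate at the boundary of its support, so a small perturbation may destroy its positivity. We correct this with exact forms coming from the concavity of tubes around $C$. Concavity of this kind, in the sense of Andreotti and Grauert \cite{AG62}, was applied to Hartshorne's problems by Schneider \cite{Sch73} and Barlet \cite{Bar87}.

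The paper is organized as follows. Section \ref{sec:pre} collects the known results that we need. In Section \ref{sec:bundles}, we construct positive forms on total spaces of vector bundles over curves. Theorem \ref{thm:main} is proved in Section \ref{sec:moving}, and Corollaries \ref{cor:Kahler} and \ref{cor:balanced} in Section \ref{sec:applications}. The last section, which is independent of Sections \ref{sec:bundles}--\ref{sec:applications}, contains the proof of Theorem \ref{thm:rigid}.

\section{Preliminaries}\label{sec:pre}

Manifolds and submanifolds are connected. We put $\ddc=\frac{i}{2\pi}\partial\bp$, so that $\ddc\log|\lambda|^2=\delta_0$ on $\bbC$. We use the same letter for a vector bundle and its total space, and we identify the base with the zero section.

A real $(n-1,n-1)$-form $\Omega$ on an $n$-fold is \emph{positive} if $\Omega\wedge i\xi\wedge\bar\xi\geq0$ for all $(1,0)$-covectors $\xi$. It is \emph{strictly positive} if the inequality is strict for $\xi\neq0$. A real $(d,d)$-form is \emph{weakly positive} if it restricts to a nonnegative volume form on every complex $d$-plane. A current of bidimension $(d,d)$ is \emph{strongly positive} if it is nonnegative on weakly positive test forms. Effective cycles are strongly positive, and in bidimension $(1,1)$ all the usual notions of positivity agree. We refer to \cite[III]{Dem12} for these matters.

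We need the comparison between forms and currents in Bott--Chern cohomology, with supports.

\begin{lemma}\label{lem:BC}
Let $M$ be a complex manifold and $k\geq1$. Let $\Phi$ be either the family of compact subsets of $M$, or the family of closed subsets on which a given continuous map $p\colon M\to\bbC$ is proper. All forms and currents below are real and have support in $\Phi$.
\begin{enumerate}
\item For every closed $(k,k)$-current $T$, there is a $(k-1,k-1)$-current $g$ such that $T+\ddc g$ is smooth.
\item If a smooth $(k,k)$-form is $\ddc$ of a current, then it is $\ddc$ of a smooth $(k-1,k-1)$-form.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[VI, \S12.1]{Dem12} (see also \cite[\S4]{Schw07}), the sequence of sheaves of smooth forms
\[
\mathscr A^{k-1,k-1}\xrightarrow{\ \partial\bp\ }\mathscr A^{k,k}\xrightarrow{\ d\ }\mathscr A^{k+1,k}\oplus\mathscr A^{k,k+1}
\]
is a part of a bounded complex of fine sheaves whose inclusion in the corresponding complex of currents is a quasi-isomorphism. The family $\Phi$ is paracompactifying, so fine sheaves are acyclic for sections with support in $\Phi$. Hence the two complexes of sections with support in $\Phi$ have the same cohomology at the middle term above. Surjectivity gives (1) and injectivity gives (2), after taking real parts.
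\end{proof}

We also recall three facts about bundles on curves.

\begin{thm}\label{thm:curves}
Let $V$ be a vector bundle on a smooth compact curve $C$, and let $\omega_C$ be a K\"ahler form on $C$ of total mass one.
\begin{enumerate}
\item {\rm(\cite{Har71})} $V$ is ample if and only if all its nonzero quotient bundles have positive degree.
\item {\rm(\cite{Ume73}, \cite{CF90})} If $V$ is ample, then it has a Griffiths positive Hermitian metric.
\item {\rm(\cite{NS65})} If $V$ is stable of slope $\mu$, then it has a Hermitian metric whose normalized curvature is $\mu\,\omega_C\cdot{\rm id}_V$.
\end{enumerate}
\end{thm}

\noindent In the situation of (3), write locally $\omega_C=\ddc\varphi$. The metric multiplied by $e^{\mu\varphi}$ is flat. Thus there are local holomorphic fibre coordinates $z$ in which the metric is $e^{-\mu\varphi}|z|^2$, where $|z|$ is the Euclidean norm.

\section{Positive forms on vector bundles over curves}\label{sec:bundles}

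\begin{defn}
Let $C$ be a smooth compact curve in a complex manifold $X$ of dimension $n\geq2$. An admissible form for $(X,C)$ is a smooth closed positive $(n-1,n-1)$-form with compact support which is strictly positive at every point of $C$.
\end{defn}

Throughout this section, $\pi\colon V\to C$ is a vector bundle of rank $n-1\geq1$ on a smooth compact curve, and $\omega_C$ is as in Theorem \ref{thm:curves}.

\subsection{Sums of stable bundles}

\begin{prop}\label{prop:split}
Assume that $V=V_1\oplus\dots\oplus V_k$, where $V_j$ is stable of slope $\mu_j>0$. Then $(V,C)$ has an admissible form.
\end{prop}

\begin{proof}
We equip $V_j$ with the metric of Theorem \ref{thm:curves}(3). Choose positive integers $a_1,\dots,a_k$ and $m$ such that $a_j\mu_j=m$ for all $j$. For $y=(y_1,\dots,y_k)\in V$, set
\[
F(y)=\sum_j|y_j|^{2a_j},\qquad H(y)=\sum_j|y_j|^2 .
\]
In the local fibre coordinates described above, $F=e^{-m\varphi}Q(z)$ with $Q(z)=\sum_j|z_j|^{2a_j}$. Hence on $V\setminus C$ we have locally
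\[
m\,\pi^*\omega_C+\ddc\log F=\ddc\log Q .
\]
The function $\log Q$ is plurisubharmonic on $\bbC^{n-1}\setminus\{0\}$. It is harmonic along each of the immersed curves $s\mapsto(e^{s/a_1}z_1,\dots,e^{s/a_k}z_k)$, so its Levi form is everywhere degenerate. Therefore
\begin{equation}\label{eq:degenerate}
m\,\pi^*\omega_C+\ddc\log F\geq0,\qquad (m\,\pi^*\omega_C+\ddc\log F)^{n-1}=0 .
\end{equation}

The form $\ddc H$ is positive definite on the fibres of $\pi$. We can thus choose $\varepsilon>0$ such that, on the compact set $\{F\leq e^3\}$, the form $m\,\pi^*\omega_C+\varepsilon\ddc H$ is positive definite and $\varepsilon H\leq1$. Let $\widetilde{\max}$ be a regularized maximum which equals the maximum when its arguments differ by at least $1$ (see \cite[I, Lemma 5.18]{Dem12}). On $\{F<e^3\}$, put
\[
\psi=\widetilde{\max}(\log F,\ \varepsilon H).
\]
Then $\psi=\varepsilon H$ where $F\leq e^{-1}$, and $\psi=\log F$ where $F\geq e^2$. We extend $\psi$ by $\log F$ to a smooth function on $V$. The closed form $\eta=m\,\pi^*\omega_C+\ddc\psi$ is semipositive, and it is positive definite near $C$. By \eqref{eq:degenerate}, $\eta^{n-1}$ vanishes outside $\{F\leq e^2\}$. Hence $\eta^{n-1}$ is admissible.
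\end{proof}

\subsection{Circle invariant currents}

Let $T$ be a closed real current of bidimension $(1,1)$ with compact support on $V$. Then $\pi_*T$ is a closed current of degree zero on $C$, that is, a constant. We denote it by $\deg T$. If $T$ is smooth, then $\deg T$ is the integral of $T$ over a fibre. For an admissible form $\Omega$, we have $\deg\Omega=\int\Omega\wedge\pi^*\omega_C>0$.

\begin{lemma}\label{lem:circle}
Assume that $T$ is invariant under multiplication by scalars of modulus one. Then $T=(\deg T)[C]+\ddc R$ for a real current $R$ with compact support.
\end{lemma}

\begin{proof}
The function $u(\lambda)=\max(0,-\log|\lambda|^2)$ on $\bbC$ is integrable and has compact support. We have $\ddc u=\sigma-\delta_0$, where $\sigma$ is the Haar probability measure of the unit circle. Let $s\colon\bbC\times V\to V$ be the scalar multiplication and set $R=s_*(u\otimes T)$. Since $s$ is holomorphic and $T$ is closed,
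\[
\ddc R=s_*(\sigma\otimes T)-s_*(\delta_0\otimes T).
\]
The first term is $T$ by invariance. The second one is $(\deg T)[C]$, because $s(0,\cdot)$ is the projection onto the zero section.
\end{proof}

\subsection{Exact forms on concave shells}

The next lemma produces exact forms which are strictly positive up to the outer boundary of their support. It is important for us that this persists when the complex structure varies.

\begin{lemma}\label{lem:shell}
Let $(J_t,\beta_t)$ be a smooth family of complex structures and Hermitian forms on a manifold of real dimension $2n\geq4$, with $t$ near $0\in\bbC$. Let $\rho$ be a smooth function such that $\Sigma=\{a\leq\rho\leq b\}$ is compact. Assume that, for $t=0$,
\begin{equation}\label{eq:concave}
\ddc\rho\wedge\beta_0^{n-2}\wedge i\partial\rho\wedge\bp\rho<0\quad\text{on }\Sigma .
\end{equation}
Set $\chi(s)=\exp(-A/(b-s))$ for $s<b$ and $\chi(s)=0$ for $s\geq b$. If $A$ is large enough, then for all sufficiently small $t$ the form
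\[
dd^c_t\big(\chi(\rho)\,\beta_t^{n-2}\big)
\]
is strictly positive on $\{a\leq\rho<b\}$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:concave} remains true for $t$ in a small closed disc, and it implies that $\partial\rho\neq0$ on $\Sigma$. The positive constants $c,K$ below are uniform on the product of $\Sigma$ and this disc, and they do not depend on $A$. We drop the index $t$ and write $\Theta=\beta^{n-2}$. Then
\[
\ddc(\chi(\rho)\Theta)=\chi''\,d\rho\wedge d^c\rho\wedge\Theta+\chi' B+\chi\,\ddc\Theta,
\]
where $B=\ddc\rho\wedge\Theta+d\rho\wedge d^c\Theta-d^c\rho\wedge d\Theta$.

For a real $(n-1,n-1)$-form $P$ and a $(1,0)$-covector $\xi$, put $P(\xi)=P\wedge i\xi\wedge\bar\xi/\beta^n$. This is a Hermitian form in $\xi$. Decompose $\xi=\tau\,\partial\rho+\xi'$ with $\tau\in\bbC$ and $\xi'$ orthogonal to $\partial\rho$. We have
\[
(d\rho\wedge d^c\rho\wedge\Theta)(\xi)\geq c|\xi'|^2,\qquad |(\ddc\Theta)(\xi)|\leq K(|\tau|^2+|\xi'|^2).
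\]
The last two summands of $B$ vanish after multiplication by $\partial\rho\wedge\bp\rho$. Hence $B(\partial\rho)<0$ by \eqref{eq:concave}. After adjusting $c$ and $K$, the Cauchy--Schwarz inequality gives
\[
-B(\xi)\geq c|\tau|^2-K|\xi'|^2 .
\]
On $[a,b)$ we have $\chi'<0$ and
\[
\frac{|\chi'|}{\chi}=\frac{A}{(b-s)^2},\qquad \frac{\chi''}{|\chi'|}=\frac{A-2(b-s)}{(b-s)^2}.
\]
Both ratios tend to $+\infty$ with $A$, uniformly on $[a,b)$. For large $A$ we deduce
\[
\ddc(\chi(\rho)\Theta)(\xi)\geq\big(c\chi''-K|\chi'|-K\chi\big)|\xi'|^2+\big(c|\chi'|-K\chi\big)|\tau|^2,
\]
and both coefficients are positive.
\end{proof}

Condition \eqref{eq:concave} is obtained by shrinking the metric in a direction of concavity. This is a familiar device in the theory of $q$-convexity (compare \cite{Dem90}).

\begin{lemma}\label{lem:metric}
Let $V$ carry a Griffiths positive metric and put $\rho(y)=\log|y|^2$. For all real numbers $a<b$, there is a Hermitian form $\beta_0$ on $V$ which satisfies \eqref{eq:concave} on $\{a\leq\rho\leq b\}$.
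\end{lemma}

\begin{proof}
The Chern connection splits $T_V$ into a horizontal line bundle and the vertical bundle $\pi^*V$. Let $\beta_0$ be the orthogonal sum of $\varepsilon\,\pi^*\omega_C$ on the first summand and of the given metric on the second one. At a point $y\neq0$, the hyperplane $\ker\partial\rho$ is the sum of the horizontal line and of the vertical space $y^\perp$. The left side of \eqref{eq:concave} has the sign of the $\beta_0$-trace of $\ddc\rho$ on this hyperplane.

On the horizontal line, $\ddc\rho$ is the opposite of the normalized curvature of $V$ evaluated on $y/|y|$, hence it is negative. So on the compact shell, the horizontal contribution to the trace is at most $-c/\varepsilon$ for some $c>0$. The vertical contribution is bounded independently of $\varepsilon$. It suffices to take $\varepsilon$ small.
\end{proof}

\subsection{An example}

\begin{example}[Normal bundles which are not ample]\label{ex:Mumford}
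If $V$ is not ample, then $(V,C)$ has no admissible form. Indeed, by Theorem \ref{thm:curves}(1) there is a stable quotient $q\colon V\to V'$ of slope $\mu\leq0$. For the metric of Theorem \ref{thm:curves}(3), the function $u(y)=|q(y)|^2$ is locally $e^{-\mu\varphi}|z|^2$. It is therefore plurisubharmonic, and $\ddc u\neq0$ at the points of $C$. An admissible form $\Omega$ would satisfy $\int\Omega\wedge\ddc u>0$, against Stokes' theorem.

This applies to Mumford's bundle of rank two and degree zero on a curve of genus at least two (\cite[I, Example 10.6]{Har70}). That bundle is strictly nef, in the sense that its tautological line bundle has positive degree on every curve. Hence Theorem \ref{thm:main} fails for strictly nef normal bundles.
\end{example}

\section{Proof of the moving theorem}\label{sec:moving}

\subsection{Setup}

We consider the following kind of degeneration.

\begin{defn}\label{defn:degeneration}
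Let $C$ be a smooth compact curve in a complex manifold $X$, and let $V$ be a vector bundle on $C$. A degeneration of $(X,C)$ to $V$ consists of a holomorphic submersion $p\colon\sX\to\bbC$, a closed submanifold $\sC\subseteq\sX$ on which $p$ is a proper submersion, and a smooth action of the circle on $\sX$ by biholomorphisms, such that
\begin{enumerate}
\item over $\bbC^*$, the pair $(\sX,\sC)$ is isomorphic to $(X\times\bbC^*,C\times\bbC^*)$;
\item the fibre of $(\sX,\sC)$ over $0$ is $(V,C)$;
\item the action preserves $\sC$ and $|p|$, and it induces on $V$ the group of multiplications by scalars of modulus one.
\end{enumerate}
\end{defn}

We will use two such degenerations.

\begin{example}\label{ex:normal}
The deformation to the normal bundle (\cite[Chapter 5]{Ful98}) is the complement of the strict transform of $X\times\{0\}$ in the blow-up of $X\times\bbC$ along $C\times\{0\}$. Let $\sC$ be the strict transform of $C\times\bbC$, and let the circle act through the factor $\bbC$. We get a degeneration of $(X,C)$ to $N_{C/X}$.
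\end{example}

\begin{example}\label{ex:graded}
Let $N$ be a vector bundle on $C$ with a filtration by subbundles. The Rees construction gives a vector bundle on $C\times\bbC$ which is the pullback of $N$ over $C\times\bbC^*$ and is the graded bundle ${\rm gr}\,N$ over $C\times\{0\}$. Its total space, with the zero section and the scalar action of the circle, is a degeneration of $(N,C)$ to ${\rm gr}\,N$.
\end{example}

\subsection{Deformation of admissible forms}

\begin{prop}\label{prop:deform}
Assume that $(X,C)$ degenerates to an ample bundle $V$, and that $(V,C)$ has an admissible form. Then $(X,C)$ has an admissible form of the shape $[C]+\ddc G$, where $G$ is a real current with compact support in $X$.
\end{prop}

\begin{proof}
We keep the notation of Definition \ref{defn:degeneration} and write $X_t=p^{-1}(t)$ and $n=\dim X$.

\medskip
\textit{1st Step. A closed extension up to an exact form.}
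The current $[\sC]$ has bidegree $(n-1,n-1)$. By Lemma \ref{lem:BC}(1), we can write
\begin{equation}\label{eq:Psi}
\Psi=[\sC]+\ddc g,
\end{equation}
where $\Psi$ is smooth and the supports of $\Psi$ and $g$ are proper over $\bbC$. After averaging, we may assume that $\Psi$ and $g$ are invariant under the circle. The restriction $\Psi_t$ of $\Psi$ to $X_t$ is a closed form of type $(n-1,n-1)$ with compact support.

By \eqref{eq:Psi}, the form $\Psi$ represents the class of $\sC$ in de Rham cohomology with supports proper over $\bbC$. A fibre of $V\to C$ meets $\sC$ transversally in one point. Hence $\deg\Psi_0=1$. Let $\Omega'$ be an admissible form for $(V,C)$. By averaging and rescaling, we may assume that it is circle invariant of degree one. Lemma \ref{lem:circle} shows that $\Omega'-\Psi_0$ is $\ddc$ of a compactly supported current. By Lemma \ref{lem:BC}(2), there is a smooth real $(n-2,n-2)$-form $S$ with compact support on $V$ such that
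\begin{equation}\label{eq:S}
\Omega'=\Psi_0+\ddc S .
\end{equation}

\medskip
\textit{2nd Step. Trivialization of a tube.}
Fix a Griffiths positive metric on $V$ and put $\rho=\log|y|^2$, with $\rho=-\infty$ on $C$. Choose $a<b-1$ such that $\Omega'$ is strictly positive on $\{\rho\leq a\}$ and
\[
(V\cap\Supp\Psi)\cup\Supp S\subseteq\{\rho<b-1\}.
\]
Let $W=\{\rho<b+1\}$, a relatively compact open subset of $V$. We lift the two real coordinate vector fields of $\bbC$ to smooth vector fields on $\sX$ tangent to $\sC$. Their flows give, for a small disc $\Delta$ around $0$, a smooth open embedding $W\times\Delta\to\sX$ over $\Delta$. It is the inclusion on $W\times\{0\}$ and it maps $C\times\{t\}$ onto $\sC\cap X_t$. In this way we regard $W$ as an open subset of $X_t$, with a complex structure $J_t$ depending smoothly on $t$. Since $\Supp\Psi$ is proper over $\bbC$, after shrinking $\Delta$ we have
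\[
\Supp\Psi_t\subseteq\{\rho<b-1\}\subseteq W\quad\text{for all }t\in\Delta .
\]

\medskip
\textit{3rd Step. Positivity on the nearby fibres.}
Let $\beta_0$ be given by Lemma \ref{lem:metric}. Denote by $\beta_t$ and $S_t$ the components of $\beta_0$ and $S$ of types $(1,1)$ and $(n-2,n-2)$ with respect to $J_t$. For small $t$, the form $\beta_t$ is Hermitian. Let $\chi$ be given by Lemma \ref{lem:shell}, applied on $W\setminus C$. Choose a smooth function $\theta$ on $W$ which vanishes near $C$ and equals $1$ on $\{\rho\geq a\}$. For $\delta>0$, set
\[
\Lambda_t=\theta\,\chi(\rho)\,\beta_t^{n-2},\qquad
\Omega_t=\Psi_t+dd^c_t(S_t+\delta\Lambda_t).
\]
Then $\Omega_t$ is a smooth closed $(n-1,n-1)$-form on $X_t$ with support in $\{\rho\leq b\}$.

By \eqref{eq:S}, we have $\Omega_0=\Omega'+\delta\,\ddc\Lambda_0$. We fix $\delta$ so small that $\Omega_0$ is strictly positive on $\{\rho\leq a\}$. It is also strictly positive on $\{a\leq\rho\leq b-1\}$, because there $\Omega'$ is positive and $\ddc\Lambda_0$ is strictly positive. By compactness, $\Omega_t$ is strictly positive on $\{\rho\leq b-1\}$ for all small $t$. On $\{b-1\leq\rho<b\}$ we have
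\[
\Omega_t=\delta\,dd^c_t\big(\chi(\rho)\beta_t^{n-2}\big),
\]
and this is strictly positive for small $t$ by Lemma \ref{lem:shell}. After shrinking $\Delta$ once more, $\Omega_t$ is admissible for $(X_t,\sC\cap X_t)$ for all $t\in\Delta$.

\medskip
\textit{4th Step. Comparison with $[C]$.}
We identify $\sX\setminus X_0$ with $X\times\bbC^*$ and denote by $q$ the projection to $X$. Let $\nu\geq0$ be a smooth $(1,1)$-form of total mass one with compact support in $\Delta\setminus\{0\}$. The average
\[
\Omega=\int_{t\in\Delta}\Omega_t\;\nu(t)
\]
is an admissible form for $(X,C)$. We multiply \eqref{eq:Psi} by the closed form $p^*\nu$ and push forward by $q$. This yields
\[
\int_{t\in\Delta}\Psi_t\;\nu(t)=[C]+\ddc q_*(g\wedge p^*\nu).
\]
Hence $\Omega=[C]+\ddc G$, where
\[
G=q_*(g\wedge p^*\nu)+\int_{t\in\Delta}(S_t+\delta\Lambda_t)\;\nu(t).
\]
Both summands have compact support in $X$.
\end{proof}

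\subsection{Proof of Theorem \ref{thm:main}}

Replacing $X$ by the connected component of $U$ which contains $C$, we may assume that $U=X$. Let $N=N_{C/X}$. We refine the Harder--Narasimhan filtration of $N$ to a filtration with stable quotients of the same slopes. These slopes are positive by Theorem \ref{thm:curves}(1). So ${\rm gr}\,N$ is ample, and $({\rm gr}\,N,C)$ has an admissible form by Proposition \ref{prop:split}. Applying Proposition \ref{prop:deform} to Example \ref{ex:graded}, we get an admissible form for $(N,C)$. A second application, to Example \ref{ex:normal}, proves the theorem.\qed

\section{Proof of the applications}\label{sec:applications}

\begin{proof}[Proof of Corollary \ref{cor:balanced}]
A strictly positive $(n-1,n-1)$-form is the $(n-1)$-th power of a unique Hermitian form (see \cite{Mic82}). Thus the form $\Omega$ of Theorem \ref{thm:main} defines a balanced metric near $C$. If $X$ is compact and covered by curves with ample normal bundle, then a finite sum of such forms is strictly positive everywhere.
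\end{proof}

For Corollary \ref{cor:Kahler}, we use the Monge--Amp\`ere method by which Demailly proved the Khovanskii--Teissier inequalities in \cite{Dem93}.

\begin{lemma}\label{lem:KT}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq2$ and $C\subseteq X$ a smooth compact curve with ample normal bundle. There is a constant $c>0$ such that
\[
\mu_*\beta\cdot C\geq c\,(\beta^n)^{1/n}
\]
for every smooth modification $\mu\colon X'\to X$ and every K\"ahler class $\beta$ on $X'$.
\end{lemma}

\begin{proof}
Fix a K\"ahler form $\omega$ on $X$ with $\int\omega^n=1$, and let $\Omega$ be as in Theorem \ref{thm:main}. There is a smooth function $f\geq0$, not identically zero, such that $\Omega\geq f\omega^{n-1}$. Choose a smooth positive volume form on $X'$ of mass one which dominates $\frac12\mu^*\omega^n$. By Yau's theorem \cite{Yau78}, the class $\beta$ contains a K\"ahler form $\gamma$ with $\gamma^n\geq\frac12(\beta^n)\,\mu^*\omega^n$. Where $\mu$ is an isomorphism, the inequality between arithmetic and geometric means gives
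\[
\gamma\wedge\mu^*\omega^{n-1}\geq(\beta^n/2)^{1/n}\,\mu^*\omega^n .
\]
Since $\Omega$ is smooth and cohomologous to $[C]$, we obtain
\[
\mu_*\beta\cdot C=\int_{X'}\gamma\wedge\mu^*\Omega\geq(\beta^n/2)^{1/n}\int_Xf\omega^n .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Kahler}]
If $T$ is a closed positive current in $\alpha$, then $\alpha\cdot C=\int T\wedge\Omega\geq0$. If equality holds, then $T$ vanishes near $C$, where $\Omega$ is strictly positive.

We use the following results of Boucksom \cite[\S\S2--3]{Bou04}. A pseudoeffective class decomposes as $\alpha=Z(\alpha)+\{N(\alpha)\}$, where $Z(\alpha)$ is modified nef and the negative part $N(\alpha)$ is an effective $\bbR$-divisor. Nef classes are modified nef, and modified nef classes are pseudoeffective. The sum of a modified nef class and a K\"ahler class is the pushforward of a K\"ahler class on a smooth modification.

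We claim that $Z\cdot C>0$ for every nonzero modified nef class $Z$. Let $\omega$ be a K\"ahler class. For $\varepsilon>0$, write $Z+\varepsilon\omega=\mu_*\beta$ with $\beta$ K\"ahler. The class $\beta+\varepsilon\mu^*\omega$ is K\"ahler and
\[
(\beta+\varepsilon\mu^*\omega)^n\geq n\varepsilon^{n-1}\,\beta\cdot\mu^*\omega^{n-1}\geq n\varepsilon^{n-1}\,Z\cdot\omega^{n-1}.
\]
By Lemma \ref{lem:KT},
\[
Z\cdot C+2\varepsilon\,\omega\cdot C\geq c\,(nZ\cdot\omega^{n-1})^{1/n}\,\varepsilon^{1-1/n}.
\]
We have $Z\cdot\omega^{n-1}>0$, as $Z$ is pseudoeffective and nonzero. If $Z\cdot C$ were zero, the inequality would fail for small $\varepsilon$. This proves the claim.

Now assume that $\alpha\cdot C=0$. Both $Z(\alpha)\cdot C$ and $N(\alpha)\cdot C$ are nonnegative, so both vanish. Hence $Z(\alpha)=0$ by the claim, and $N(\alpha)$ is disjoint from $C$ by the first paragraph. Finally, the claim shows that $C$ is positive on every nonzero nef class, which means that its class is in the interior of the dual cone.
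\end{proof}

\noindent A compact submanifold $Y$ of positive dimension with ample normal bundle is projective. A smooth complete intersection curve of very ample divisors in $Y$ has ample normal bundle in $X$. So Corollary \ref{cor:Kahler} also gives $Z(\alpha)=0$ for every pseudoeffective class $\alpha$ with $\alpha|_Y=0$, as in Theorem \ref{thm:Ottem}.

\section{Proof of the rigidity in higher dimension}\label{sec:rigid}

As in \cite{FL82}, the submanifold will be the zero section of an ample vector bundle. We choose the bundle so that its total space carries a holomorphic $1$-form with values in a line bundle which is negative along a surface factor of the base. We then perform, against a current, the integration by parts which underlies the vanishing theorems of Akizuki--Nakano and Bogomolov (compare \cite{Dem02}).

\begin{lemma}\label{lem:support}
Let $\pi\colon N\to Y$ be a vector bundle on a projective manifold of dimension $d$, and let $dV$ be a volume form on $Y$. Let $T$ be a closed strongly positive current of bidimension $(d,d)$ with compact support on $N$. If the measure $T\wedge\pi^*dV$ is carried by a closed analytic subset $A\subseteq N$, then $\Supp T\subseteq A$.
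\end{lemma}

\begin{proof}
By the Skoda--El Mir theorem (\cite[III, \S2]{Dem12}), the current $T'=\mathbf 1_{N\setminus A}T$ is closed. Let $\kappa$ be a K\"ahler form on the quasi-projective manifold $N$. Since $N$ retracts onto $Y$, the form $\kappa^d$ is cohomologous to a multiple of $\pi^*dV$. As $T'$ has compact support and $T'\wedge\pi^*dV=0$, we get $\int T'\wedge\kappa^d=0$. Hence $T'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Set $r=n-d\geq2$.

\medskip
\textit{1st Step. The construction.}
By \cite{Deb05}, there is a submanifold $Z_1$ of dimension $r$ in an abelian variety such that $\Omega^1_{Z_1}$ is ample. Let $L$ be a symmetric ample line bundle on the abelian variety. For $m\gg0$, the twist of $\Omega^1_{Z_1}$ by $-\frac1{m^2}c_1(L)$ is still ample. Let $Z$ be a component of the preimage of $Z_1$ under multiplication by $m$. Then $Z\to Z_1$ is finite \'etale, and $\Omega^1_Z\otimes L^{-1}$ is ample.

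Let $Y_0\subseteq Z$ be a smooth surface cut out by $r-2$ very ample divisors, and put $N_0=(\Omega^1_Z\otimes L^{-1})|_{Y_0}$. We have an exact sequence
\[
0\to K_0\to N_0\to\Omega^1_{Y_0}\otimes L^{-1}\to0,
\]
where $K_0$ is a sum of $r-2$ duals of ample line bundles. Put
\[
Y=Y_0\times\bbP^{d-2},\qquad N=N_0\boxtimes\sO(1),\qquad K=K_0\boxtimes\sO(1).
\]
The bundle $N$ is ample of rank $r$. Let $U$ be its total space, $\pi\colon U\to Y$ the projection, and $X$ the projective completion of $U$.

We choose positively curved metrics on $L|_{Y_0}$ and $\sO(1)$, with local weights $\varphi_L$ and $\varphi_P$. Set
\[
\theta_L=i\partial\bp\varphi_L,\qquad \theta_P=i\partial\bp\varphi_P,\qquad \nu=\theta_P^{d-2},\qquad dV=\theta_L^2\wedge\nu .
\]
We use the same symbols for the pullbacks to $U$. Note that $\theta_P\wedge\nu=0$. If $d=2$, then $\theta_P=0$ and $\nu=1$. Let $T$ be a closed strongly positive current of bidimension $(d,d)$ with compact support in $U$.

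\medskip
\textit{2nd Step. $T$ is supported in $K$.}
The tautological section of $\pi^*N$ maps to a section of $\pi^*(N/K)$. We view the latter as a holomorphic $1$-form $\lambda$ on $U$ with values in $\pi^*(L^{-1}\boxtimes\sO(1))$. It involves only the differentials of the coordinates of $Y_0$, and it vanishes exactly on $K$. With $\varphi=\varphi_L-\varphi_P$, the expression $\Gamma=ie^{\varphi}\lambda\wedge\bar\lambda$ defines a smooth $(1,1)$-form on $U$, and
\[
i\partial\bp\Gamma=(\theta_L-\theta_P)\wedge\Gamma+e^{\varphi}\,\sigma\wedge\bar\sigma,
\qquad\text{where }\sigma=\partial\lambda+\partial\varphi\wedge\lambda .
\]
Since $T$ and $\nu$ are closed, it follows that
\[
0=\int T\wedge\theta_L\wedge\Gamma\wedge\nu+\int T\wedge e^{\varphi}\sigma\wedge\bar\sigma\wedge\nu .
\]
As $\sigma$ has type $(2,0)$, the form $\sigma\wedge\bar\sigma\wedge\nu$ is weakly positive, and the second integral is nonnegative. Moreover $\theta_L\wedge\Gamma\wedge\nu=h\,dV$ for a smooth function $h\geq0$ whose zero set is $K$. Therefore the measure $T\wedge dV$ is carried by $K$. By Lemma \ref{lem:support}, we have $\Supp T\subseteq K$.

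\medskip
\textit{3rd Step. $T$ is supported in $Y$.}
We may assume that $r>2$. By the support theorem for normal currents (\cite[III, \S2]{Dem12}), we can regard $T$ as a closed strongly positive current on the manifold $K$. Equip each summand of $K_0$ with a negatively curved metric. The squared norm on $K$ is then $u=\sum_ju_j$, where locally
\[
u_j=|z_j|^2e^{\varphi_j-\varphi_P},\qquad i\partial\bp\varphi_j\geq c\,\theta_L,
\]
with a constant $c>0$. We have $i\partial\bp u_j\geq u_j\,i\partial\bp(\varphi_j-\varphi_P)$, and hence $i\partial\bp u\geq u\,(c\,\theta_L-\theta_P)$. Consequently
\[
0=\int T\wedge i\partial\bp u\wedge\theta_L\wedge\nu\geq c\int u\;T\wedge dV .
\]
Thus $T\wedge dV$ is carried by $Y=\{u=0\}$, and $\Supp T\subseteq Y$ by Lemma \ref{lem:support}. A closed positive current of bidimension $(d,d)$ supported in a connected $d$-dimensional submanifold is a multiple of the current of integration. This completes the proof.
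\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complete}]
The case $d=1$ follows from Theorem \ref{thm:main}, and the case $d=n-1$ from \cite[III, Theorem 4.2]{Har70}. Theorem \ref{thm:rigid} gives a counterexample for every other value of $d$.
\end{proof}

\end{document}
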